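\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cone}{\mathcal{C}}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title[Soliton resolution for massless scalar fields]
{Soliton resolution for 1D scalar field models with massless vacua}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the soliton resolution, for all finite energy solutions and in continuous time, for the one-dimensional scalar field models whose vacua are massless, such as the $\phi^8$ model with potential $(1-\phi^2)^4$. We also prove that a kink is asymptotically stable as soon as one of its two vacua is massless.
\end{abstract}

\maketitle

\section{Introduction and main results}

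This article deals with the long time behaviour of the real scalar field equation
\begin{equation}\label{SF}
\partial_t^2\phi-\partial_x^2\phi+W'(\phi)=0,\qquad (t,x)\in\R\times\R,
\end{equation}
for a smooth potential $W$ such that
\begin{equation}\label{HW}
W\geqslant 0,\quad \mbox{each zero of $W$ has finite order},\quad
\int_{-\infty}^0\sqrt W=\int_0^{+\infty}\sqrt W=+\infty .
\end{equation}
The zeros of $W$ are called vacua. A vacuum $a$ is \emph{massive} if $W''(a)>0$, as in the $\phi^4$ and sine-Gordon models, and \emph{massless} otherwise. Massless vacua occur in higher order field theories, the basic examples being the two $\phi^8$ models
\begin{equation}\label{phi8}
W(\phi)=(1-\phi^2)^4\qquad\mbox{and}\qquad W(\phi)=\phi^4(1-\phi^2)^2 .
\end{equation}
See \cite{Lo,CDD,Man} for the physical background.

The flow of \eqref{SF} preserves the energy $E=\int_\R e$ and the momentum $\int_\R p$, where
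\[
e=\tfrac12\phi_t^2+\tfrac12\phi_x^2+W(\phi),\qquad p=-\phi_t\phi_x .
\]
It is a classical consequence of d'Alembert's formula that initial data of finite energy generate a unique global solution, with $\phi_t,\phi_x\in C^0(\R,L^2(\R))$. This solution is bounded, and it converges as $x\to\pm\infty$ to two vacua which do not depend on $t$. Below, the word \emph{solution} always means finite energy solution. Translations, reflections in $t$ or $x$ and Lorentz transformations map solutions to solutions.

We call \emph{kink} any non-constant static solution $H$. It satisfies $(H')^2=2W(H)$ and is strictly monotone between two consecutive vacua. It approaches a massive vacuum exponentially, and a massless one at an algebraic rate. For $c\in(-1,1)$, it yields the travelling wave
\[
\phi(t,x)=H_c(x-ct)\quad\mbox{where}\quad H_c(x)=H\Big(\frac{x}{\sqrt{1-c^2}}\Big).
\]

The soliton resolution conjecture predicts that any solution eventually splits into localised coherent structures and radiation. Let us review what is known for~\eqref{SF}. First, for the integrable sine-Gordon equation, a resolution into kinks, breathers and radiation was obtained in \cite{CLL} by inverse scattering, for generic data in weighted spaces.

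Second, for non-integrable models, the available results describe solutions close to kinks. Asymptotic stability was proved in \cite{KMM} for odd perturbations of the $\phi^4$ kink, and in \cite{KMMV} under a repulsivity condition on $W$. See \cite{CLY} for moving kinks with an internal mode. Kink-antikink pairs and clusters of minimal energy are classified in \cite{JKL,JL1}. These works concern massive vacua. In the massless case, the continuous spectrum of the linearised operator reaches the translation mode, and we are not aware of any asymptotic stability result.

Lastly, large data results for non-integrable wave equations are known in other settings. In dimension one, convergence to stationary states holds when the nonlinearity is confined to a bounded interval \cite{Ko}, and solutions of the defocusing power equation, which has no kink, tend to zero \cite{LT,WY}. In higher dimensions, the soliton resolution is known for energy-critical problems under symmetry; see for instance \cite{DKM,JL2}. To our knowledge, it has remained open for every non-integrable model \eqref{SF} admitting kinks.

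Our main result settles the conjecture when all the vacua are massless, and so for the first model in \eqref{phi8}.

\begin{theorem}\label{thmSR}
Assume \eqref{HW} and that all the vacua are massless. Let $\phi$ be a solution of \eqref{SF}. There exist $N\geqslant0$, vacua $a_0,\dots,a_N$, kinks $H^j$ joining $a_{j-1}$ to $a_j$, speeds $-1<c_1\leqslant\dots\leqslant c_N<1$ and smooth functions $y_1,\dots,y_N$ such that, setting
\[
\varepsilon_1=\phi-a_0-\sum_{j=1}^N\big(H^j_{c_j}(x-y_j(t))-a_{j-1}\big),\qquad
\varepsilon_2=\phi_t+\sum_{j=1}^Nc_j(H^j_{c_j})'(x-y_j(t)),
\]
the following holds as $t\to+\infty$. One has $y_j'\to c_j$, $y_{j+1}-y_j\to+\infty$,
\begin{equation}\label{SR1}
\|\varepsilon_1(t)\|_{L^\infty(\R)}\to0,\qquad
\int_{|x|<bt}\big((\partial_x\varepsilon_1)^2+\varepsilon_2^2\big)\to0\quad\mbox{for all $b\in(0,1)$,}
\end{equation}
and
\begin{equation}\label{SR2}
\int_\R\big(\varepsilon_2+\sgn(x)\,\partial_x\varepsilon_1\big)^2\to0,\qquad
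\int_\R W(\phi)\to\sum_{j=1}^N\int_\R W(H^j_{c_j}).
\end{equation}
\end{theorem}

In other words, the radiation vanishes uniformly, is purely outgoing, moves asymptotically at the speed of light and carries no potential energy. For the next result, which covers both models in \eqref{phi8}, one massless vacuum is enough.

\begin{theorem}\label{thmAS}
Assume \eqref{HW}. Let $\phi$ be a solution of \eqref{SF} whose limit $a$ at $-\infty$ is massless and differs from its limit at $+\infty$. There exist a kink $H$ with $H(-\infty)=a$, a speed $c\in(-1,1)$ and a smooth function $y$ with $y'(t)\to c$ such that, for all $A>0$,
\begin{equation}\label{AS}
\lim_{t\to+\infty}\big\|(\phi,\phi_t)(t,y(t)+\cdot)-(H_c,-cH_c')\big\|_{(H^1\times L^2)(-A,A)}=0 .
\end{equation}
\end{theorem}

Both theorems rest on the fact that kinks and vacua are the only solutions which do not radiate into a massless vacuum.

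\begin{theorem}\label{thmNR}
Assume \eqref{HW}. Let $\phi$ be a solution of \eqref{SF} whose limit at $+\infty$ is massless, and let $c\in(-1,1)$. If
\begin{equation}\label{NR}
\lim_{t\to\pm\infty}\int_{x>ct+\eta|t|}e(t,x)\,\textnormal{d}x=0\quad\mbox{for all $\eta>0$,}
\end{equation}
then either $\phi$ is constant, or $\phi(t,x)=H_c(x-ct)$ for some kink $H$.
\end{theorem}

\begin{remark}
Non-zero radiation cannot be approximated in $\dot H^1\times L^2$ by a free wave $f(x-t)+g(x+t)$, since $\|\varepsilon_1\|_{L^\infty}\to0$ would force $f'=g'=0$. This explains the form of \eqref{SR1}-\eqref{SR2}. The same phenomenon is discussed in \cite{LT} in the absence of kinks.
\end{remark}

\begin{remark}
Theorem \ref{thmAS} contains asymptotic stability in the usual sense. Suppose that $\phi$ has the same limits as a kink $H^0$ of energy $M$ and that $E\leqslant(1+\epsilon)M$. For $\epsilon$ small, inequality \eqref{Bog} below prevents $\phi$ from approaching a third vacuum, so $H$ is a translate of $H^0$. Moreover, $M(1-c^2)^{-1/2}\leqslant E$ gives $c^2\leqslant2\epsilon$.
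\end{remark}

\begin{remark}
Theorem \ref{thmNR} excludes breathers, wobbling kinks and bound states of several kinks, whether periodic in time or not. (For the time-periodic case, see \cite{Co}.) Its conclusion is false for massive vacua, because of the sine-Gordon breathers, and we do not obtain the soliton resolution for the $\phi^4$ or $\phi^6$ models.
\end{remark}

The proof of Theorem \ref{thmNR} resembles, and in its final virial step follows, the argument by which Martel and Rialland \cite{MR} exclude internal modes for the Zakharov system. They observe that a localised mode emits nothing in the gapless acoustic component. That component can thus be integrated from spatial infinity, and the problem becomes overdetermined. A factorisation then leads to a transformed problem without potential, on which a virial argument succeeds only because of this extra information. Here, the massless vacuum plays the part of the acoustic component. We integrate the equation from infinity in \S\ref{S:duh}, factorise the linearised operator in \S\ref{S:tr}, and close the virial argument in \S\ref{S:vir} by means of the decay that this integration provides. The asymptotics needed in between use the Lyapunov functional of Antonini and Merle \cite{AM} and the self-similar profiles of Merle and Zaag \cite{MZ1}, both from the theory of blow-up, with $t$ and $x$ exchanged. For a pure power nonlinearity, \S\ref{S:prof}-\ref{S:vir} are closely related to the Liouville theorem of \cite{MZ2}.

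To deduce Theorems \ref{thmSR} and \ref{thmAS}, we follow the compactness and rigidity scheme of \cite{MM,DKM}. We show in Section \ref{S:lim} that, for any potential satisfying \eqref{HW}, every non-constant limit of translates $\phi(t_n+\cdot,x_n+\cdot)$ with $t_n\to+\infty$ satisfies \eqref{NR}. The tool is the Airy function of the energy-momentum tensor. For a gas with non-negative pressure, this function is convex (see \cite{Se}). For \eqref{SF} the pressure has no sign, but we prove that convexity holds up to a sublinear error, by a touching argument in the spirit of viscosity solutions \cite{ALL}. The proofs are completed in Section~\ref{S:res}.

\subsection*{Notation}
We set $\square=\partial_t^2-\partial_x^2$ and $\nabla=(\partial_t,\partial_x)$. For $P=(t_0,x_0)$, the cone opening to the right of $P$ is
\[
\Cone(P)=\{(t,x):x-x_0\geqslant|t-t_0|\}.
\]
The constants $C$, and those implicit in $\lesssim$, may depend on $W$ and on the solution under study.

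\section{Basic properties}

Let $\phi$ be a solution. The function $G(\phi)=\int_0^\phi\sqrt{2W}$ is a homeomorphism of $\R$, and we have the Bogomolny inequality
\begin{equation}\label{Bog}
|G(\phi(t,x_2))-G(\phi(t,x_1))|\leqslant\int_{x_1}^{x_2}e(t).
\end{equation}
D'Alembert's formula gives, for all $t,s$ and almost all $x$,
\begin{equation}\label{transp}
(\phi_x\mp\phi_t)(t\pm s,x+s)=(\phi_x\mp\phi_t)(t,x)+\int_0^sW'(\phi)(t\pm s',x+s')\,\text{d}s'.
\end{equation}
With $\sigma=\frac12\phi_t^2+\frac12\phi_x^2-W(\phi)$, the local conservation laws are
\begin{equation}\label{cons}
\partial_te+\partial_xp=0,\qquad\partial_tp+\partial_x\sigma=0 .
\end{equation}
Since $|p|\leqslant e$, the energy in $[x_1+|s|,x_2-|s|]$ at time $t+s$ is at most the energy in $[x_1,x_2]$ at time $t$ (finite speed of propagation).

By \eqref{cons}, we may define the \emph{Airy function} $\Theta\in C^1(\R^2)$ by
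\[
\Theta(0,0)=0,\qquad\partial_x\Theta=\int_{-\infty}^xe,\qquad\partial_t\Theta=-\int_{-\infty}^xp .
\]
It satisfies $|\Theta_t|,|\Theta_x|\leqslant E$ and $\Theta_{xx}=e$, $\Theta_{tx}=-p$, $\Theta_{tt}=\sigma$. For $v\in\R$, its second derivative in the direction $(1,v)$ is
\begin{equation}\label{Pi}
\Pi_v:=\sigma-2vp+v^2e=\tfrac12(\phi_t+v\phi_x)^2+\tfrac12(\phi_x+v\phi_t)^2-(1-v^2)W(\phi).
\end{equation}
In particular, $\Theta$ is convex in $x$, and along all lines of direction $(1,v)$ with $|v|\geqslant1$.

The closure of the range of $\phi$ contains finitely many vacua. We fix $\delta>0$ so small that each such vacuum $a$ is at distance more than $3\delta$ from any other vacuum and that, for $|u|\leqslant\delta$,
\begin{equation}\label{delta}
\begin{aligned}
&W(a+u)\gtrsim u^2,\quad |uW'(a+u)-2W(a+u)|\lesssim|u|^3&&\mbox{if $a$ is massive,}\\
&W(a+u)\gtrsim u^q,\quad uW'(a+u)\geqslant3W(a+u)&&\mbox{if $a$ is massless,}
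\end{aligned}
\end{equation}
where the even integer $q\geqslant4$ is the order of the zero $a$. For $u=\phi-a$, we have
\begin{gather*}
\square(u^2)=2\big(\phi_t^2-\phi_x^2-uW'(\phi)\big),\\
(1-v^2)(\phi_t^2-\phi_x^2)=(\phi_t+v\phi_x)^2-(\phi_x+v\phi_t)^2 .
\end{gather*}
Inserting these identities in \eqref{Pi}, we obtain for $|v|\leqslant1$
\begin{equation}\label{Pi1}
\Pi_v\geqslant(1-v^2)\big(\tfrac14\square(u^2)+\tfrac12uW'(\phi)-W(\phi)\big)
\end{equation}
and, if $a$ is massless and $|u|\leqslant\delta$,
\begin{equation}\label{Pi2}
\begin{aligned}
\Pi_v-\tfrac15(1-v^2)\square(u^2)
&\geqslant\tfrac1{10}(\phi_t+v\phi_x)^2+\tfrac9{10}(\phi_x+v\phi_t)^2+\tfrac15(1-v^2)W(\phi)\\
&\geqslant\tfrac15(1-|v|)^2e .
\end{aligned}
\end{equation}

We end this section with a unique continuation property, which is used twice.

\begin{lemma}\label{lemUC}
Let $d$ be continuous on a cone $\Cone(P)$ and tend to $0$ at infinity. Assume that $d_{xx}-d_{tt}=Vd$ in the interior of $\Cone(P)$, with $|V|\lesssim(1+x^2)^{-1}$. If $d=0$ on some cone $\Cone(P')\subset\Cone(P)$, then $d=0$ on $\Cone(P)$.
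\end{lemma}

\begin{proof}
For $(t,x)\in\Cone(P)$ and $s>0$,
\[
d(t,x)+d(t,x+2s)-d(t+s,x+s)-d(t-s,x+s)=\frac12\iint Vd,
\]
the integral being taken over the square with these four vertices. The sections of $\Cone(P)\setminus\Cone(P')$ at fixed $x$ have bounded length. Letting $s\to+\infty$, we find that the bounded function $D(x)=\max_t|d(t,x)|$ satisfies
\[
D(x)\leqslant C\int_x^{+\infty}\frac{D(\xi)}{1+\xi^2}\,\text{d}\xi .
\]
Gronwall's lemma gives $D=0$.
\end{proof}

\section{Proof of non-existence of non-radiating solution}\label{S:NR}

In this section, we prove Theorem \ref{thmNR}. Let $a$ be the limit of $\phi$ at $+\infty$ and $q\geqslant4$ its order. We set
\[
u=\phi-a,\qquad k=\frac2{q-2}\in(0,1],
\]
and we write $W'(a+u)=\gamma u^{q-1}+O(u^q)$, where $\gamma>0$.

\subsection{Reduction to the zero speed case}

Let $\Theta^+=\Theta-xE+t\int_\R p$, so that $\Theta^+_x=-\int_x^{+\infty}e$ and $\Theta^+_t=\int_x^{+\infty}p$. Assumption \eqref{NR} means that $\nabla\Theta^+\to0$ at infinity in each sector $\{x-ct\geqslant\eta|t|\}$. By \eqref{Bog}, we also have $\phi\to a$ there.

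The Lorentz transformation $\Lambda(t,x)=(1-c^2)^{-1/2}(t+cx,x+ct)$ maps each sector $\{x\geqslant\eta|t|\}$ into one of the previous sectors. A direct computation shows that $\partial_x^2(\Theta^+\circ\Lambda)$ is the energy density of the solution $\phi\circ\Lambda$. Hence $\phi\circ\Lambda$ tends to $a$ at $+\infty$ and satisfies \eqref{NR} with speed $0$. We may therefore assume that $c=0$.

\subsection{Uniform upper bound on the tail}

Let $\beta=\frac1{40}$. By \eqref{NR} and \eqref{Bog}, for each $\eta\in(0,\beta]$ there exists $R_\eta\geqslant1$ such that $|u|\leqslant\delta$ for $x\geqslant R_\eta+\eta|t|$. Define
\[
\Omega=\bigcup_{0<\eta\leqslant\beta}\{x>2R_\eta+2\eta|t|\}.
\]
This open set contains $\Cone(P)$ whenever $P\in\Omega$. It also contains every sector $\{x\geqslant\eta|t|\}$ and every cone $\Cone(P)$, up to a bounded set.

\begin{lemma}\label{lemKO}
For $(t,x)\in\Omega$, one has $\int_x^{+\infty}e(t)\lesssim x^{-1-2k}$ and $|u(t,x)|\lesssim x^{-k}$.
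\end{lemma}

\begin{proof}
Let $(t_0,2R)\in\Omega$. Then $|u|\leqslant\delta$ for $x\geqslant R+\beta|t-t_0|$. Fix a smooth function $\zeta\geqslant0$, supported in $[1,2]$, with $\int\zeta^4=1$. For $t\geqslant t_0$, set
\[
\lambda=R+\beta(t-t_0),\qquad\Psi(t,x)=\int_{-\infty}^{x/\lambda}\zeta^4 .
\]
With $\zeta$ evaluated at $x/\lambda$, we have $\Psi_x=\lambda^{-1}\zeta^4$ and
\[
|\Psi_t|\leqslant2\beta\Psi_x,\qquad|\Psi_{tx}|\lesssim\lambda^{-2}\zeta^3,\qquad|\square\Psi_x|\lesssim\lambda^{-3}\zeta^2,\qquad\zeta^5\lesssim\Psi,
\]
where the last estimate comes from $(\zeta^5)'\lesssim\zeta^4$. Consider
\[
J=\int_\R\Psi(\beta e+p),\qquad B=\int_\R\big(2\Psi_xuu_t-\Psi_{tx}u^2\big).
\]
Using \eqref{cons}, $|p|\leqslant e$, and then \eqref{Pi2} with $v=0$,
\[
J'\geqslant\int_\R\Psi_x(\sigma-4\beta e)\geqslant\frac1{10}\int_\R\Psi_xe+\frac15B'+\frac15\int_\R u^2\,\square\Psi_x .
\]
Since $\frac{2q}{q-2}=2+2k$ and $q\geqslant4$, Young's inequality and \eqref{delta} give, for $j=2,3$ and any $\epsilon>0$,
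\[
\lambda^{-2}\zeta^ju^2\leqslant\epsilon\,\zeta^{2j}W(\phi)+C_\epsilon\lambda^{-2-2k}\quad\mbox{on $[\lambda,2\lambda]$.}
\]
The case $j=2$ yields $(J-\frac15B)'\geqslant-C\lambda^{-2-2k}$. The case $j=3$, together with $\lambda^{-1}\zeta^4|uu_t|\leqslant\epsilon\zeta^5u_t^2+C_\epsilon\lambda^{-2}\zeta^3u^2$, yields
\[
|B|\leqslant\beta\int_\R\Psi e+C\lambda^{-1-2k}.
\]
By \eqref{NR}, $J$ and $B$ tend to $0$ as $t\to+\infty$. Integrating in time, we get at $t=t_0$
\[
\int_\R\Psi\big(\tfrac45\beta e+p\big)\leqslant CR^{-1-2k}.
\]
The same argument backwards in time gives this inequality with $-p$ in place of~$p$. Adding the two, we obtain $\int_{2R}^{+\infty}e(t_0)\lesssim R^{-1-2k}$, which is the first estimate. By \eqref{Bog}, it implies $|u|^{1+q/2}\lesssim x^{-1-2k}$. This is the second estimate, because $k(1+\frac q2)=1+2k$.
\end{proof}

\subsection{Resolution from infinity}\label{S:duh}

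Let $(t,x_1)\in\Omega$. By Lemma \ref{lemKO}, the left-hand side of \eqref{transp} tends to $0$ in $L^2(x_1,+\infty)$ as $s\to+\infty$. Thus, on $\Omega$,
\begin{equation}\label{Duh}
(u_x\mp u_t)(t,x)=-\int_0^{+\infty}W'(a+u)(t\pm s,x+s)\,\text{d}s .
\end{equation}
Since $|W'(a+u)|\lesssim x^{-k(q-1)}=x^{-k-2}$, the function $u$ is of class $C^1$ on $\Omega$ and $|\nabla u|\lesssim x^{-k-1}$. More generally, $u$ is smooth on $\Omega$ and
\begin{equation}\label{symb}
|\nabla^ju|\leqslant C_j\,x^{-k-j}\quad\mbox{on $\Omega$, for all $j\geqslant0$.}
\end{equation}
Indeed, assume \eqref{symb} up to order $j$. As $|W^{(i+1)}(a+u)|\lesssim|u|^{\max(q-1-i,0)}$ and $x\geqslant1$, the chain rule gives $|\nabla^j(W'(a+u))|\lesssim x^{-k-2-j}$. Differentiating \eqref{Duh} $j$ times, we obtain \eqref{symb} at order $j+1$.

\subsection{Asymptotic profile of the tail}\label{S:prof}

Define $\kappa_0>0$ by $\gamma\kappa_0^{q-2}=k(k+1)$.

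\begin{lemma}\label{lemProf}
There exists $\kappa_*\in\{-\kappa_0,0,\kappa_0\}$ such that, for all $j\geqslant0$,
\[
\lim_{x\to+\infty}\ \sup_{|t|\leqslant x}\ x^{k+j}\big|\nabla^j\big(u-\kappa_*x^{-k}\big)\big|=0 .
\]
\end{lemma}

\begin{proof}
Let $\lambda_n\to+\infty$. By \eqref{symb}, a subsequence of $\lambda_n^ku(\lambda_nt,\lambda_nx)$ converges in $C^\infty_{\rm loc}(\{x>0\})$ to a function $U$ such that
\begin{equation}\label{eqU}
U_{xx}-U_{tt}=\gamma U^{q-1},\qquad|U|\lesssim x^{-k}\quad\mbox{on $\{x>0\}$.}
\end{equation}

We first show that $U$ is self-similar in $\Cone(0,0)$. Write $u(t,x)=x^{-k}w(s,\xi)$ with $s=\ln x$ and $\xi=t/x$. For $s$ large and $|\xi|\leqslant1$, the function $w$ and its derivatives are bounded and, with $\rho=(1-\xi^2)^k$,
\[
w_{ss}-2\xi w_{s\xi}-(2k+1)w_s=\frac1\rho\big(\rho(1-\xi^2)w_\xi\big)_\xi-k(k+1)w+\gamma w^{q-1}+O(e^{-ks}).
\]
Multiplying by $\rho w_s$ and integrating by parts, we get
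\begin{multline*}
\frac{\text{d}}{\text{d}s}\int_{-1}^1\Big(\frac{w_s^2}2+\frac{1-\xi^2}2w_\xi^2+\frac{k(k+1)}2w^2-\frac\gamma qw^q\Big)\rho\,\text{d}\xi\\
=2k\int_{-1}^1w_s^2(1-\xi^2)^{k-1}\,\text{d}\xi+O(e^{-ks}).
\end{multline*}
The integral on the left is bounded, so $\int^{+\infty}\!\int_{-1}^1w_s^2\,\text{d}\xi\,\text{d}s<+\infty$. It follows that $U=x^{-k}f(t/x)$ for $|t|\leqslant x$, where $f$ is smooth on $[-1,1]$ and satisfies
\[
f'(\xi)=(1-\xi^2)^{-k-1}\int_\xi^1\big(\gamma f^{q-1}-k(k+1)f\big)\rho .
\]
Two such functions satisfy $|f_1'-f_2'|(\xi)\leqslant C\sup_{[\xi,1]}|f_1-f_2|$ for $\xi\in[0,1]$. Hence $f$ is determined by $f(1)$, first on $[0,1]$, then on $[-1,1]$ by the Cauchy-Lipschitz theorem. Now, for $|v|<1$, the functions
\[
K_v=\kappa_0(1-v^2)^{k/2}(x-vt)^{-k}
\]
are self-similar solutions of the equation in \eqref{eqU}, and $K_v(1,1)=\kappa_0\big(\frac{1+v}{1-v}\big)^{k/2}$ takes every positive value. Therefore, for $|t|\leqslant x$, either $U=0$ or $U=\pm K_v$ for some~$v$.

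Next, we show that $v=0$ in the second case. Let $P=(t_0,x_0)$ be such that $x_0>\max(0,vt_0)$. On $\Cone(P)$, both $U$ and $K_v$ are $O(x^{-k})$. Since $k(q-2)=2$, Lemma~\ref{lemUC} applies to $U\mp K_v$ and gives $U(P)=\pm K_v(P)$. If $v\neq0$, letting $P$ tend to $(1/v,1)$ contradicts the bound in \eqref{eqU}.

Thus $U\in\{0,\pm\kappa_0x^{-k}\}$ for $|t|\leqslant x$. The continuous function $w(s,0)$ has its cluster values in a finite set, so it has a limit $\kappa_*$. Then $U=\kappa_*x^{-k}$ for $|t|\leqslant x$, whatever the sequence $(\lambda_n)$, which proves the lemma.
\end{proof}

Suppose that $\kappa_*=0$. Then $n_R=\sup_{\Cone(0,R)}x^k|u|$ tends to $0$ as $R\to+\infty$. By \eqref{Duh}, we have $|u_x|\leqslant Cn_R^{q-1}x^{-k-1}$ on $\Cone(0,R)$, and so $n_R\leqslant Cn_R^{q-1}$ with $C$ independent of $R$. Hence $u=0$ on $\Cone(0,R)$ for $R$ large. In the next two subsections, we treat the case $\kappa_*\neq0$.

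\subsection{The transformed problem}\label{S:tr}

Set $Q=u_x$. By Lemma \ref{lemProf}, we can fix $R$ large so that, on $\Cone(0,R)$,
\begin{equation}\label{Q}
|Q|\gtrsim x^{-k-1},\qquad\frac{Q_x}Q\leqslant0,\qquad\Big|\frac{Q_t}Q\Big|\leqslant\frac1{4x}.
\end{equation}
Both $Q$ and $u_t$ are annihilated by the linearised operator $\square+W''(\phi)$. Since $Q$ does not vanish, this operator factorises as
\[
\square+W''(\phi)=S^*S-T^*T\quad\mbox{where}\quad S=\partial_x-\frac{Q_x}Q,\quad T=\partial_t-\frac{Q_t}Q .
\]
This is a time-dependent analogue of the identity $L_-=S^*S$ used in \cite{MR}. Let $z=u_t/Q$, so that $Su_t=Qz_x$ and $Tu_t=Qz_t$. The equation of $u_t$ becomes $(Q^2z_x)_x=(Q^2z_t)_t$, that is
\begin{equation}\label{eqz}
z_{xx}-z_{tt}=-2\frac{Q_x}Qz_x+2\frac{Q_t}Qz_t .
\end{equation}
This problem has no potential. The absence of radiation enters through \eqref{symb}, which gives, together with \eqref{Q},
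\begin{equation}\label{decz}
|\nabla z|\lesssim x^{-1}\quad\mbox{on $\Cone(0,R)$.}
\end{equation}

\subsection{Virial argument on the transformed problem}\label{S:vir}

We use the multiplier $x^{1/2}z_x$ on $\Cone(0,R)$. For $x\geqslant R$, let
\[
I(x)=\int_{|t|\leqslant x-R}(z_x^2+z_t^2)\,\text{d}t .
\]
Integrating by parts in $t$, then using \eqref{eqz} and \eqref{Q}, we find
\begin{align*}
I'(x)&=(z_x+z_t)^2(x-R,x)+(z_x-z_t)^2(R-x,x)+2\int_{|t|\leqslant x-R}z_x(z_{xx}-z_{tt})\,\text{d}t\\
&\geqslant-\frac1x\int_{|t|\leqslant x-R}|z_xz_t|\,\text{d}t\geqslant-\frac{I(x)}{2x}.
\end{align*}
Thus $x^{1/2}I$ is non-negative and non-decreasing. By \eqref{decz}, it is $O(x^{-1/2})$, so $I=0$ and $z$ is constant. Lemma \ref{lemProf} shows that $z\to0$ at infinity. Hence $u_t=0$ on $\Cone(0,R)$.

\subsection{Conclusion}

In all cases, $\phi(t,x)=h(x)$ on some cone $\Cone(0,R)$, where $h''=W'(h)$. By \eqref{symb}, we have $(h')^2=2W(h)$. Extend $h$ to a maximal solution of $h''=W'(h)$ on an interval $(x_*,+\infty)$, and let $P=(t_0,x_0)$ with $x_0>x_*$. On $\Cone(P)$, the functions $\phi-a$ and $h-a$ are bounded, and they are $O(x^{-k})$ at infinity. Lemma~\ref{lemUC}, applied to $\phi-h$, shows that $\phi=h$ for all $t$ and all $x>x_*$. Since $\phi$ is bounded, so are $h$ and $h'$, and thus $x_*=-\infty$. The solution $\phi$ is static, and Theorem \ref{thmNR} is proved.

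\section{Absence of radiation in the limit}\label{S:lim}

In this section, $W$ is any potential satisfying \eqref{HW} and $\phi$ is any solution.

\subsection{Almost convexity of the Airy function}

\begin{lemma}\label{lemConv}
There exists $C>0$ such that, for all $P\in\R^2$, $v\in\R$, $L\geqslant1$ and $s\in[0,L]$, setting $\nu=(1,v)$,
\[
\Theta(P+s\nu)\leqslant\Big(1-\frac sL\Big)\Theta(P)+\frac sL\,\Theta(P+L\nu)+CL^{\frac{10}{11}}.
\]
\end{lemma}

\begin{proof}
For $|v|\geqslant1$, the function $\Theta$ is convex in the direction $\nu$. For $|v|<1$ and $L$ bounded, the estimate follows from the Lipschitz bound on $\Theta$. So we take $|v|<1$ and $L$ large. The constants below depend only on $W$, $E$ and the range of $\phi$, and we take $P=(0,0)$ to simplify the notation. Set
\[
r=L^{\frac6{11}},\qquad\kappa=L^{-\frac{10}{11}},\qquad\omega=C_0L^{-\frac{12}{11}},
\]
where $C_0$ is fixed below. Let $\chi\geqslant0$ be smooth, supported in $[-1,1]^2$, with integral~$1$. Let $\chi_r=r^{-2}\chi(\cdot/r)$ and $\Theta_r=\chi_r*\Theta$, so that $|\Theta_r-\Theta|\leqslant2Er$. The function
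\[
F(t,x)=\Theta_r(t,x)-\Big(1-\frac tL\Big)\Theta(0,0)-\frac tL\,\Theta(L\nu)-\kappa(x-vt)^2-\omega t(L-t)
\]
attains its maximum over $[0,L]\times\R$ at some point $(t_0,x_0)$.

Suppose that $0<t_0<L$. On the one hand, $(\partial_t+v\partial_x)^2F\leqslant0$ at this point, which means that
\begin{equation}\label{touch}
(\chi_r*\Pi_v)(t_0,x_0)\leqslant-2\omega .
\end{equation}
On the other hand, the inequality $F(t_0,x_0+5r)+F(t_0,x_0-5r)\leqslant2F(t_0,x_0)$ reads
\[
\int_\R(5r-|x-x_0|)_+\,(\chi_r*e)(t_0,x)\,\text{d}x\leqslant50\kappa r^2 .
\]
Thus there exists $t_1\in[t_0-r,t_0+r]$ such that $\int_{|x-x_0|\leqslant3r}e(t_1)\leqslant50\kappa r$. By finite speed of propagation,
\begin{equation}\label{small}
\int_{|x-x_0|\leqslant r}e(t)\leqslant50\kappa r=50L^{-\frac4{11}}\quad\mbox{for $|t-t_0|\leqslant r$.}
\end{equation}
At each such time, $W(\phi)$ is small at some point of $[x_0-r,x_0+r]$, and the oscillation of $G(\phi)$ on this interval is small by \eqref{Bog}. By continuity of $\phi$, for $L$ large there is a single vacuum $a$ such that $u=\phi-a$ satisfies $|u|\leqslant\delta$ on the square $|t-t_0|,|x-x_0|\leqslant r$.

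We now use \eqref{Pi1}. Integrating by parts, $|\chi_r*\square(u^2)|\lesssim r^{-2}$. If $a$ is massless, then $\frac12uW'(\phi)-W(\phi)\geqslant0$ on the square. If $a$ is massive, this quantity is $O(|u|^3)$. In that case, \eqref{delta}, \eqref{small} and the Sobolev inequality give $u^2\lesssim\kappa r$ on the square, and so $(\chi_r*|u|^3)(t_0,x_0)\lesssim r^{-1}(\kappa r)^{3/2}$. In both cases,
\[
(\chi_r*\Pi_v)(t_0,x_0)\geqslant-C_1\big(r^{-2}+r^{\frac12}\kappa^{\frac32}\big)=-2C_1L^{-\frac{12}{11}},
\]
with $C_1$ independent of $C_0$. For $C_0=2C_1$, this contradicts \eqref{touch}.

Therefore $t_0\in\{0,L\}$, and
\[
F(s\nu)\leqslant F(t_0,x_0)\leqslant2Er+\sup_{\xi\in\R}\big(E|\xi|-\kappa\xi^2\big)\lesssim r+\kappa^{-1}.
\]
Since $r+\kappa^{-1}+\omega L^2\lesssim L^{10/11}$, the lemma follows.
\end{proof}

\subsection{Asymptotic distribution of the energy}

Fix $v\in\R$ and let $g(t)=\Theta(t,vt)$. For all $t\in\R$ and $1\leqslant s\leqslant s'$, we claim that
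\begin{equation}\label{slopes}
\frac{g(t\pm s)-g(t)}s\leqslant\frac{g(t\pm s')-g(t)}{s'}+Cs^{-\frac1{11}}.
\end{equation}
For $s'\leqslant2s$, this is Lemma \ref{lemConv}. The general case follows by summing the errors along the dyadic scales $s,2s,4s,\dots$

Taking $t=0$ in \eqref{slopes}, we see that the upper limit of $g(s)/s$ as $s\to+\infty$ is at most its lower limit. Hence
\[
\theta(v)=\lim_{t\to+\infty}\theta_t(v),\quad\mbox{where}\quad\theta_t(v)=\frac{\Theta(t,vt)}t,
\]
exists for all $v$. The functions $\theta_t$ are convex, so $\theta$ is convex and the convergence is locally uniform. Note that $\theta_t''$ is the image of the measure $e(t)\,\text{d}x$ by the map $x\mapsto x/t$. By finite speed of propagation, $\mu=\theta''$ is a finite measure supported in $[-1,1]$ and, for any bounded continuous function $\psi$,
\begin{equation}\label{mu}
\lim_{t\to+\infty}\int_\R\psi\Big(\frac xt\Big)e(t,x)\,\text{d}x=\int\psi\,\text{d}\mu .
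\end{equation}

We use \eqref{slopes} twice more: at the point $t$ with the sign $+$ and $s'\to+\infty$, and at the point $t+s$ with the sign $-$ and $s'=t+s$. This gives, for $t\geqslant0$ and $s\geqslant1$,
\begin{equation}\label{pinch}
\theta_{t+s}(v)-Cs^{-\frac1{11}}\leqslant\frac{\Theta(t+s,v(t+s))-\Theta(t,vt)}s\leqslant\theta(v)+Cs^{-\frac1{11}} .
\end{equation}

\subsection{The limit solutions}

\begin{proposition}\label{propLim}
Let $t_n\to+\infty$ and $x_n\in\R$. Up to a subsequence, the functions $\phi_n=\phi(t_n+\cdot,x_n+\cdot)$ converge locally uniformly on $\R^2$ to a solution $\widetilde\phi$. If $\widetilde\phi$ is not constant then, up to a further subsequence, the following holds.
\begin{itemize}
\item The ratio $x_n/t_n$ tends to some $c\in(-1,1)$ such that $\mu(\{c\})>0$.
\item For all $\eta>0$, the energy of $\widetilde\phi$ in $\{|x-ct|\geqslant\eta|t|\}$ tends to $0$ as $t\to\pm\infty$.
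\item $\nabla\phi_n(0,\cdot)\to\nabla\widetilde\phi(0,\cdot)$ in $L^2_{\rm loc}(\R)$.
\end{itemize}
\end{proposition}

\begin{proof}
By the energy bound, the functions $\phi_n$ are bounded and equicontinuous. We extract a subsequence such that $\phi_n\to\widetilde\phi$ locally uniformly and $\nabla\phi_n(0)$ converges weakly in $L^2$. Passing to the limit in d'Alembert's formula and in \eqref{transp}, we see that $\widetilde\phi$ is a solution and that $\nabla\phi_n(t)\rightharpoonup\nabla\widetilde\phi(t)$ for all $t$.

Assume that $\widetilde\phi$ is not constant, so that it has positive energy. By finite speed of propagation, $|x_n|-t_n$ is bounded above, and we may assume that $x_n/t_n\to c\in[-1,1]$. By \eqref{mu} and weak lower semicontinuity, $\mu(\{c\})>0$.

We may also assume that $\Theta(t_n+\cdot,x_n+\cdot)-\Theta(t_n,x_n)$ converges locally uniformly to a Lipschitz function $\widetilde\Theta$. For fixed $(t,x)$, apply \eqref{pinch} at time $t_n+t$ with the speed $v_n=(x_n+x)/(t_n+t)$, which tends to $c$. In the limit,
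\begin{equation}\label{affine}
\big|\widetilde\Theta(t+s,x+cs)-\widetilde\Theta(t,x)-s\,\theta(c)\big|\leqslant C|s|^{\frac{10}{11}}
\end{equation}
for $s\geqslant1$. Since $(t,x)$ is arbitrary, this holds for $s\leqslant-1$ as well.

Suppose that $|c|=1$. Along each line of direction $(1,c)$, the function $\widetilde\Theta$ is convex, hence affine by \eqref{affine}. By \eqref{Pi}, $(\partial_t\phi_n+c\,\partial_x\phi_n)^2\to0$ in the sense of distributions. Thus $\widetilde\phi_t+c\widetilde\phi_x=0$, so that $\square\widetilde\phi=0$ and $W'(\widetilde\phi)=0$. The integrable function $W(\widetilde\phi)$ is then independent of $x$, so it vanishes, and $\widetilde\phi$ is a vacuum. This contradiction shows that $|c|<1$.

For each $t$, the energy density of $\phi_n(t)$ converges vaguely to the measure $m_t=\partial_x^2\widetilde\Theta(t,\cdot)$, which dominates the energy density of $\widetilde\phi(t)$. The convex functions $f_t(\xi)=\widetilde\Theta(t,ct+\xi)-t\,\theta(c)$ satisfy $\|f_t-f_0\|_{L^\infty}\lesssim|t|^{10/11}$ for $|t|\geqslant1$. In particular, $f_t'(\pm\infty)=f_0'(\pm\infty)$. By convexity, as $|t|\to+\infty$,
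\begin{align*}
m_t\big([ct+\eta|t|,+\infty)\big)&\leqslant f_t'(+\infty)-\frac{f_t(\eta|t|)-f_t(0)}{\eta|t|}\\
&=f_0'(+\infty)-\frac{f_0(\eta|t|)-f_0(0)}{\eta|t|}+o(1)\to0 .
\end{align*}
The same holds for $m_t((-\infty,ct-\eta|t|])$, which proves the second point.

Finally, let $d_n^\pm=(\partial_x\mp\partial_t)(\phi_n-\widetilde\phi)$ and let $I$ be a compact interval. For fixed $t$, \eqref{transp} shows that $d_n^\pm(t,\cdot\pm t)-d_n^\pm(0,\cdot)\to0$ in $L^2(I)$. Using also the weak convergence of $\nabla\phi_n(t)$, we obtain
\[
\limsup_{n\to+\infty}\|d_n^\pm(0)\|_{L^2(I)}^2\leqslant\limsup_{n\to+\infty}\|(\partial_x\mp\partial_t)\phi_n(t)\|_{L^2(I\pm t)}^2\leqslant4\,m_t(I\pm t).
\]
Since $|c|<1$, the right-hand side tends to $0$ as $t\to+\infty$. This is the third point.
\end{proof}

\section{Proof of the soliton resolution}\label{S:res}

\subsection{Following one kink}

\begin{lemma}\label{lemK}
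Let $a$ be a massless vacuum in the closure of the range of $\phi$. Assume either that $\ell\equiv-\infty$ and $\phi(t,-\infty)=a$, or that $\ell$ is a $C^1$ function with $|\ell'|\leqslant1$ for large $t$. Set
\[
Y(t)=\inf\{x>\ell(t):|\phi(t,x)-a|\geqslant\delta\}\in(-\infty,+\infty]
\]
and assume that $Y(t)-\ell(t)\to+\infty$. Then either $Y(t)=+\infty$ for all large $t$, or \eqref{AS} holds for some kink $H$ with $H(-\infty)=a$, some $c\in(-1,1)$ and some smooth function $y$ such that $y-Y\to0$ and $y'\to c$.
\end{lemma}

\begin{proof}
Let $t_n\to+\infty$ be such that $Y(t_n)<+\infty$, and apply Proposition \ref{propLim} with $x_n=Y(t_n)$. The limit satisfies $|\widetilde\phi(0,x)-a|\leqslant\delta$ for $x\leqslant0$, with equality at $x=0$. Hence it is not constant, and it tends to $a$ at $-\infty$. Theorem \ref{thmNR}, applied to $\widetilde\phi(t,-x)$, shows that along a subsequence
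\begin{equation}\label{limK}
\widetilde\phi(t,x)=H_c(x-ct),\qquad c=\lim\frac{Y(t_n)}{t_n},\qquad\mu(\{c\})>0 .
\end{equation}
Here $H$ is one of the at most two kinks with $H(-\infty)=a$ and $|H(0)-a|=\delta$.

Since $|H-a|>\delta$ on $(0,+\infty)$, the local uniform convergence gives $Y(t_n+s)\leqslant Y(t_n)+2$ for $|s|\leqslant1$ and $n$ large in the subsequence. The sequence $(t_n)$ being arbitrary, we have $Y(t+s)\leqslant Y(t)+2$ for all large $t$ and all $|s|\leqslant1$. So either $Y=+\infty$ for all large $t$, or $Y$ is finite for all large $t$ and $|Y(t+s)-Y(t)|\leqslant2$.

Consider the second case. The cluster values of $Y(t)/t$ form an interval. By \eqref{limK}, they are all atoms of $\mu$, so there is only one, which we call $c$. Moreover, $x=cs$ is the only point where $|H_c(x-cs)-a|=\delta$. Thus \eqref{limK} implies that, uniformly for $|s|\leqslant1$,
\[
Y(t+s)-Y(t)\to cs\qquad\mbox{and}\qquad\phi(t+s,Y(t+s))-\phi(t,Y(t))\to0 .
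\]
In particular, $\phi(t,Y(t))\in\{a-\delta,a+\delta\}$ is eventually constant, and this determines~$H$. The limit \eqref{limK} is therefore independent of the sequence. By the last point of Proposition \ref{propLim}, \eqref{AS} holds with $Y$ in place of $y$. To conclude, we take for $y$ a mollification, by an even kernel with compact support, of the piecewise affine interpolation of $Y$ at large integer times.
\end{proof}

Under the assumptions of Theorem \ref{thmAS}, we apply Lemma \ref{lemK} with $\ell\equiv-\infty$. Since $\phi(t,+\infty)\neq a$, the function $Y$ is finite, and Theorem \ref{thmAS} follows.

\subsection{Extraction of all the kinks}

From now on, all the vacua are massless. We apply Lemma \ref{lemK} first with $a_0=\phi(t,-\infty)$ and $\ell\equiv-\infty$. Each time it produces a triple $(H^j,c_j,y_j)$, we set $a_j=H^j(+\infty)$ and choose $A_j$ such that $|H^j_{c_j}-a_j|\leqslant\delta/2$ on $[A_j,+\infty)$. We then apply the lemma again with $a=a_j$ and $\ell=y_j+A_j$. The assumption $Y-\ell\to+\infty$ follows from \eqref{AS}. If a new kink is found, we thus have $y_{j+1}-y_j\to+\infty$ and $c_{j+1}\geqslant c_j$.

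The kinks move apart, and their energies are bounded below because only finitely many vacua are involved. Hence the process stops after some number $N\geqslant0$ of kinks. Set $y_0=-\infty$ and $y_{N+1}=+\infty$. For $A$ and $t$ large, we have
\begin{equation}\label{between}
|\phi(t,x)-a_j|\leqslant\delta\quad\mbox{for}\quad y_j(t)+A<x<y_{j+1}(t)-A,\quad0\leqslant j\leqslant N .
\end{equation}

To prove that $\|\varepsilon_1(t)\|_{L^\infty}\to0$, it suffices to show that $\varepsilon_1(t_n,x_n)\to0$ along a subsequence of any given sequence with $t_n\to+\infty$. If $x_n-y_j(t_n)$ has a bounded subsequence for some $j$, this follows from \eqref{AS}. Otherwise, we may assume that $x_n-y_j(t_n)\to+\infty$ and $y_{j+1}(t_n)-x_n\to+\infty$ for some $j$. By \eqref{between}, the limit $\widetilde\phi$ given by Proposition \ref{propLim} satisfies $|\widetilde\phi(0,\cdot)-a_j|\leqslant\delta$ on $\R$, so it is not a travelling kink. By Proposition \ref{propLim} and Theorem \ref{thmNR}, it is the constant $a_j$. Again $\varepsilon_1(t_n,x_n)\to0$.

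\subsection{Description of the radiation}

Let $E_j$ be the energy of the travelling wave $H^j_{c_j}(x-c_jt)$, and let $\mu_0$ be the sum of the point masses $E_j$ placed at $c_j$. By \eqref{AS} and \eqref{mu}, we have $\mu\geqslant\mu_0$. We claim that
\begin{equation}\label{atoms}
\mu=\mu_0\quad\mbox{on $(-1,1)$.}
\end{equation}
We use a virial functional of the type employed in many-body scattering \cite{Gr}. Let $\psi\geqslant0$ be smooth with compact support in $(-1,1)$, and write $v=x/t$. By \eqref{cons},
\[
\frac{\text{d}}{\text{d}t}\int_\R\Big(p\int_{-1}^v\psi(s)\,\text{d}s-e\int_{-1}^vs\psi(s)\,\text{d}s\Big)\,\text{d}x=\frac1t\int_\R\psi(v)\,\Pi_v\,\text{d}x,
\]
and the functional on the left is bounded. Let $\Phi$ be a smooth bounded function such that $\Phi(\phi)=\phi-a_j$ for $|\phi-a_j|\leqslant\delta$, $0\leqslant j\leqslant N$. Set
\begin{align*}
\mathcal N&=\partial_t(\Phi(\phi)\phi_t)-\partial_x(\Phi(\phi)\phi_x)=\Phi'(\phi)(\phi_t^2-\phi_x^2)-\Phi(\phi)W'(\phi),\\
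\mathcal D&=\Pi_v-\tfrac25(1-v^2)\,\mathcal N .
\end{align*}
Since $\int_{|x|<t}|\nabla\phi|\lesssim t^{1/2}$, an integration by parts shows that the integral of $t^{-1}\psi(v)(1-v^2)\mathcal N$ over $[1,T]\times\R$ is bounded uniformly in $T$. The same is then true for $t^{-1}\psi(v)\mathcal D$, and so
\begin{equation}\label{liminf}
\liminf_{t\to+\infty}\int_\R\psi(v)\,\mathcal D\,\text{d}x\leqslant0 .
\end{equation}

Outside the intervals $|x-y_j|\leqslant A$, we have $\mathcal D\geqslant\frac15(1-|v|)^2e$ for $|v|\leqslant1$, by \eqref{between} and \eqref{Pi2}. Inside, we use \eqref{AS}. For the travelling wave $H_c(x-ct)$, one has $\Pi_c=0$ and $\mathcal N=-(1-c^2)(\Phi(H_c)H_c')'$, whose integral over $\R$ is zero. Hence the contribution of these intervals to \eqref{liminf} vanishes when we let $t\to+\infty$ and then $A\to+\infty$. With \eqref{mu}, we obtain
\[
\int\psi(v)(1-|v|)^2\,\text{d}(\mu-\mu_0)\leqslant0,
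\]
which proves \eqref{atoms}.

Let $b\in(0,1)$ be larger than all the $|c_j|$. By \eqref{mu} and \eqref{atoms}, the energy in $\{|x|<bt\}$ tends to $\sum_jE_j$. By \eqref{AS}, the part of this energy lying at distance more than $A$ from all the $y_j$ tends to $0$ as $t\to+\infty$ and then $A\to+\infty$. This completes the proof of \eqref{SR1}, and it proves \eqref{SR2} with the integrals on the left restricted to $|x|<bt$.

It remains to treat the region $|x|>bt$. Let $v\in\{b,2\}$. The convex functions $s\mapsto t^{-1}\Theta(t+ts,vt+ts)$ converge, for $s>-1$, to $(1+s)\,\theta\big(\frac{v+s}{1+s}\big)$. By \eqref{atoms}, $\theta$ is affine near $v$ and on the segment between $v$ and $1$. Therefore the derivatives at $s=0$ converge:
\[
(\Theta_t+\Theta_x)(t,vt)\to\theta(v)+(1-v)\theta'(v)=\theta(1).
\]
Subtracting the limits for $v=2$ and $v=b$, we get
\[
\int_{bt}^{2t}\Big(\frac12(\phi_t+\phi_x)^2+W(\phi)\Big)=\int_{bt}^{2t}(e-p)\to0 .
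\]
The energy in $\{x>2t\}$ tends to $0$ by finite speed of propagation, and the region $x<-bt$ is handled by reflection. Since the functions $(H^j_{c_j})'(\cdot-y_j)$ tend to $0$ in $L^2(|x|>bt)$, we obtain \eqref{SR2}. Theorem \ref{thmSR} is proved.

\end{document}
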